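\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}
\parskip=\smallskipamount

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\af}{{\mathfrak a}}
\newcommand{\mX}{{\mathfrak X}}
\newcommand{\mM}{{\mathfrak M}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\ba}{\backslash}
\newcommand{\ov}{\overline}
\newcommand{\HS}{{\rm HS}}
\newcommand{\cu}{{\rm cus}}
\newcommand{\nc}{{\rm nc}}
\newcommand{\re}{{\rm res}}
\newcommand{\di}{{\rm disc}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
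\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Spectral side]{Effective bounds for the spectral side of the Arthur trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $G$ be a connected reductive group over $\Q$ and let $\A$ be the ring of ad\`eles. Arthur's noninvariant trace formula expands a distribution $J$ on $G(\A)^1$ in two ways:
$$\sum_{\mathfrak o}J_{\mathfrak o}(f)=J(f)=\sum_{\chi\in\mX}J_\chi(f).$$
Our subject is the size of the spectral side, which is the sum over the cuspidal data $\chi$. By \cite[II, Theorem 8.2]{A3} it is a finite linear combination of the integral-series
$$\sum_{\pi\in\Pi_\di(M(\A)^1)}\int_{i(\af_L^G)^*}\tr\bigl(\mM_L(P,\lambda)M_{P|P}(s,0)\rho_\pi(P,\lambda,f)\bigr)\,d\lambda .$$
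Here $M\subset L$ are Levi subgroups, $P\in\cP(M)$, and $\rho_\pi(P,\lambda)$ is the induced representation on the space $\cA^2_\pi(P)$ of square integrable automorphic forms of type $\pi$. The operator $\mM_L(P,\lambda)$ is a multidimensional logarithmic derivative of intertwining operators, and $M_{P|P}(s,0)$ is unitary. Absolute convergence of the spectral side means the finiteness of
$$I_L(P,f)=\sum_\pi\int_{i(\af_L^G)^*}\|\mM_L(P,\lambda)\rho_\pi(P,\lambda,f)\|_{\rm tr}\,d\lambda,$$
where $\|\cdot\|_{\rm tr}$ is the trace norm.

M\"uller \cite[Theorem 0.1]{Mu2} proved this under hypotheses on the local components of automorphic representations. M\"uller and Speh \cite{MS} settled the case of $\GL_n$. Finis, Lapid and M\"uller \cite{FLM1} proved it for every $G$ and every $f$ all of whose derivatives are integrable. Their theorem gives no information on how $I_L(P,f)$ grows with the level of $f$. Bounds that are uniform in the level have so far rested on two properties, called (BD) and (TWN) in \cite{FLM2}. The local property (BD) has recently been proved for all groups by Glazer, Lapid, Mao and Shusterman \cite{GLMS}. The global property (TWN) is deduced from analytic properties of automorphic $L$-functions. It is known for inner forms of $\GL_n$, quasi-split classical groups and $G_2$ \cite{FL2}, and it is open in general. In this paper we obtain bounds for arbitrary groups without it.

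To state the results, let $m=\dim G$ and let $r_0$ be the semisimple $\Q$-rank of $G$. Let $K(N)$ be the principal congruence subgroup of level $N$ and $e_N$ its normalized characteristic function. Put $\|f\|_k=\sum_D\|D*f\|_{L^1}$, where $D$ runs over a basis of the elements of degree $\le k$ in the enveloping algebra.

\begin{theo}\label{th1}
Let $G$ be any connected reductive group over $\Q$. Put $q=\dim\af_L^G$ and
$$\kappa=m\cdot\min\bigl(q+1,\max(r_0,1)\bigr).$$
For every $\epsilon>0$ there exists $C>0$ such that
$$I_L(P,f)\le C\,N^{\kappa+\epsilon}\,\|f\|_{\kappa+1}$$
for all $N\ge1$ and all bi-$K(N)$-invariant $f$ of class $C^{\kappa+1}$ on $G(\A)^1$.
\end{theo}

This contains the convergence theorems quoted above. We have $\kappa=m$ for the discrete terms $L=G$ of any group, and for all terms if $r_0\le1$. For semisimple $G$ the discrete spectrum alone forces the exponent of $N$ and the number of derivatives to be at least $m$ (see the end of \S4).

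In applications one needs more than an upper bound: the non-cuspidal part of the spectral side should be smaller than the main term. Let $\mX_\nc\subset\mX$ be the set of data attached to proper Levi subgroups, and let $R_\re$ be the representation on the residual spectrum. We call $G$ \emph{almost simple} if it is semisimple and almost simple over $\Q$. This includes all absolutely almost simple groups over number fields, by restriction of scalars.

\begin{theo}\label{th2}
Let $G$ be almost simple. There exists $\delta>0$ with the following property. Let $S\ni\infty$ be a finite set of places and let $h\in C_c^\infty(G(\Q_S))$ be bi-$K_\infty$-finite. Then for all $N$ prime to $S$,
$$\sum_{\chi\in\mX_\nc}|J_\chi(h\otimes e_N)|+\|R_\re(h\otimes e_N)\|_{\rm tr}\le C_h\,N^{m-\delta}.$$
\end{theo}

The contribution of the identity to the geometric side has size $N^{m+o(1)}|h(1)|$, so this is a power saving.

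\begin{cor}\label{cor3}
For every almost simple $G$, the principal congruence subgroups have the limit multiplicity property of \cite{FLM2}.
\end{cor}

This was proved for $\GL_n$ and $\SL_n$ in \cite{FLM2}. For other groups it was known under (TWN) \cite[Corollary 1.6]{GLMS}.

We have a similar saving in the spectral aspect. Let $\widetilde X=G(\R)/K_\infty$ and $n=\dim\widetilde X$. For a torsion free congruence subgroup $\Gamma\subset G(\Q)$ and $\tau\in\Pi(K_\infty)$, let $N_\cu(\lambda;\tau)$ and $N_\re(\lambda;\tau)$ count the cuspidal and the residual eigenvalues $\le\lambda$ of the Bochner Laplacian on the bundle over $\Gamma\ba\widetilde X$ defined by $\tau$.

\begin{theo}\label{th4}
Let $G$ be almost simple. There exists $\delta>0$ such that for all $\Gamma$ and $\tau$ as above, as $\lambda\to\infty$,
$$N_\cu(\lambda;\tau)=\frac{\dim\tau\cdot\vol(\Gamma\ba\widetilde X)}{(4\pi)^{n/2}\,\Gamma(\frac n2+1)}\,\lambda^{n/2}+O(\lambda^{n/2-\delta}),\qquad N_\re(\lambda;\tau)=O(\lambda^{n/2-\delta}).$$
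\end{theo}

For these groups this proves Sarnak's conjecture as stated in \cite[\S1]{Mu3}. The cuspidal asymptotic was known for split adjoint groups \cite{LV}, \cite{Ma}, and with a power saving for the spherical spectrum of Chevalley groups \cite{FL4}. M\"uller \cite{Mu3} proved the conjecture, with a better residual exponent, under a hypothesis on $L$-functions that implies (TWN). For general $G$ the residual spectrum was only known to satisfy polynomial bounds, such as $O(\lambda^{2n})$ \cite{Mu1}; see also Ji \cite{Ji}.

We point out what is not proved. One expects Theorem \ref{th1} to hold with $\kappa=m$ throughout. We do not obtain this when $r_0\ge2$ and $L\ne G$, because we estimate the $q$ logarithmic derivatives in $\mM_L$ one at a time. We do not prove (TWN), and Theorem \ref{th2} treats only principal congruence subgroups. The preprint \cite{GLMS} is used only in Theorem \ref{th1} for $L\neq G$.

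The proofs have two main steps. The first is Proposition \ref{p2.1}. It bounds the dimension of a space of automorphic forms whose constant terms are ``outgoing'' by a single truncated Hilbert--Schmidt norm, in any rank. The idea comes from the scattering theory of Lax and Phillips \cite{LP} and its higher rank version \cite{Se}. We use the Hecke algebra at an auxiliary prime in place of the wave equation. Residual forms are outgoing, and so are the polar parts of cuspidal Eisenstein series of rank one. Thus we can count both, and Theorem \ref{th1} follows by the scheme of \cite{Mu2} and \cite{FLM1}.

The second step shows that the non-cuspidal part of this Hilbert--Schmidt norm is small. Lindenstrauss and Venkatesh \cite{LV} observed that the parameters of an Eisenstein series at different places are linked by a character of the id\`ele class group, and Finis and Lapid \cite{FL4} made quantitative use of this. We attach an amplifier, in the sense of \cite{IS}, to each such character. At level $N$ there are too many characters to treat one by one. We separate them by means of the representation theory of $G(\Z/N\Z)$.

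The paper is organized as follows. In \S1 we collect the known results that we use. In \S2 we study outgoing forms. In \S3 we count the discrete spectrum and the poles of the global normalizing factors, and in \S4 we prove Theorem \ref{th1}. The amplification is carried out in \S5. The remaining results are deduced in \S6.

\section{Preliminaries}

\subsection{}
We use the notation of \cite{Mu2}, except that unipotent radicals are denoted by $U_P$. Fix a minimal parabolic subgroup $P_0=M_0U_0$ and an admissible maximal compact subgroup $K=K_\infty K_f$, with $\vol(K_f)=1$. Put $[G]=G(\Q)A_G(\R)^0\ba G(\A)$. Let $R$ be the regular representation on $L^2([G])=L^2_\cu\oplus L^2_\nc$, where $L^2_\nc$ is the orthogonal complement of the cusp forms. We write $R_\cu(f)$, $R_\nc(f)$, $R_\chi(f)$ for $R(f)$ composed with the corresponding projections.

In \S\S1 and 2 we write $\af_Q$ for $\af_Q^G$, with the inner product given by the Killing form. For standard $Q$ we write $Z=Z^Q+Z_Q$ according to $\af_0=\af_0^Q\oplus\af_Q$. Let $\hat\Delta_Q^\vee$ be the basis of $\af_Q$ dual to $\Delta_Q$, and let $\rho^\vee$ be the sum of the elements of $\hat\Delta_0^\vee$. Put $d(T)=\min_{\alpha\in\Delta_0}\alpha(T)$. We write $T\preceq T'$ if $\varpi(T)\le\varpi(T')$ for all $\varpi\in\hat\Delta_0$. Let $\cC=\{T: d(T)\ge d_0\}$ with $d_0$ a large constant.

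Throughout, $N\ge1$ is the level and $t\ge2$ is a bound for the spectral parameter. The letters $C,c$ denote positive constants, independent of $N$ and $t$, which may change from line to line. We write $A\lesssim B$ if $A\ll_\epsilon(Nt)^\epsilon B$ for every $\epsilon>0$.

\subsection{}\label{s1.2}
Fix a faithful representation of $G$ in which $K_f$ is the group of matrices that are integral and invertible over $\hat\Z$. It defines $K(N)$. If $H$ is $G$, a parabolic subgroup or its unipotent radical, the image of $H(\A_f)\cap K_f$ in $K_f/K(N)$ has order $N^{\dim H+o(1)}$.

Let $\Delta=1-\Omega+2\Omega_K=1-\sum X_i^2$, where $X_i$ is an orthonormal basis of the Lie algebra of $G(\R)^1$. Choose an approximate identity $b_t\ge0$ on $G(\R)^1$ with the following properties. It is symmetric, invariant under conjugation by $K_\infty$, and has integral $1$. It is supported in the ball of radius $c/t$, with $c$ small, and its derivatives of order $k$ are $O(t^{k+\dim G(\R)^1})$. In a unitary representation $\pi$ we have $\|\pi(g)v-v\|\le{\rm dist}(g,1)\langle\pi(\Delta)v,v\rangle^{1/2}$. Hence
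\begin{equation}\label{1.1}
\|\pi(b_t)-1\|\le 1/2\quad\text{on the spectral subspace }\Delta\le t^2 .
\end{equation}
Note that $\pi(b_t)$ commutes with $\pi(\Delta)$. For $\tau\in\Pi(K_\infty)$ let $e_\tau$ be the central idempotent. Put
$$f_{N,t}=b_t\otimes e_N,\qquad f^\tau_{N,t}=(e_\tau*b_t)\otimes e_N .$$

\subsection{}\label{s1.3}
Let $T\in\cC$. Arthur's truncation operator $\Lambda^T$ is the orthogonal projection onto the space of $\phi\in L^2([G])$ such that, for all standard $Q$, $\phi_Q(x)=0$ whenever $\varpi(H_Q(x)-T)>0$ for some $\varpi\in\hat\Delta_Q$ \cite[\S1]{A1}. It fixes cusp forms and maps automorphic forms to rapidly decreasing functions. We have $\Lambda^T\phi=\phi$ on the compact $K$-invariant set
$$[G]_T=\{x: H_0(\gamma x)\preceq T\text{ for all }\gamma\in G(\Q)\}.$$
The description of the image has two consequences. First, $\|\Lambda^T\phi\|\le\|\Lambda^{T'}\phi\|$ if $T\preceq T'$. Second, if $g$ is supported on elements of height at most $e^\ell$, then $R(g)^*$ maps the image of $\Lambda^T$ into that of $\Lambda^{T+C\ell\rho^\vee}$. Therefore
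\begin{equation}\label{1.2}
\Lambda^TR(g)=\Lambda^TR(g)\Lambda^{T+C\ell\rho^\vee}.
\end{equation}
These facts extend to automorphic forms, and they hold for the truncation operators $\Lambda^{T,Q}$ of the Levi subgroups $M_Q$. For $H\in\af_Q$ put
$$B^T_Q(\phi,H)=e^{-2\rho_Q(H)}\int_K\int_{M_Q(\Q)\ba M_Q(\A)^1}|\Lambda^{T,Q}\phi_Q(e^Hxk)|^2\,dx\,dk .$$
This depends on $T$ only through $T^Q$.

Let $T'\in T+\ov{\af_0^+}$. Let $\Gamma_Q$ be the characteristic function of the set of $H\in T_Q+\af_Q^+$ with $\varpi(H)\le\varpi(T')$ for all $\varpi\in\hat\Delta_Q$. The combinatorial identity of \cite[\S2]{A2} gives
$$\Lambda^{T'}\phi(x)=\sum_Q\sum_{\gamma\in Q(\Q)\ba G(\Q)}\Gamma_Q(H_Q(\gamma x))\,\Lambda^{T,Q}\phi(\gamma x).$$
Pairing with $\phi$ and unfolding, we get
\begin{equation}\label{1.3}
\|\Lambda^{T'}\phi\|^2=\sum_Q\int_{\af_Q}\Gamma_Q(H)\,B_Q^T(\phi,H)\,dH .
\end{equation}
Fix sufficiently regular points $E_Q\in\af_Q^+$. Take $T=Z-E_Q$ and $T'=Z+E_Q$ in \eqref{1.3} and keep only the term $Q$. This shows that
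\begin{equation}\label{1.4}
\int_{\|H-Z_Q\|\le1}B_Q^Z(\phi,H)\,dH\le\|\Lambda^{Z+E_Q}\phi\|^2\qquad\text{if }Z-E_Q\in\cC .
\end{equation}

\subsection{}\label{s1.4}
For $F\in C_c^\infty(G(\A)^1)$, the distribution $J_\chi(F)$ is a value of a polynomial $J^T_\chi(F)$ of degree $\le r_0$ in $T$. By \cite[I, Proposition 2.2]{A3},
\begin{equation}\label{1.5}
J_\chi^T(F)=\tr\bigl(\Lambda^TR_\chi(F)\Lambda^T\bigr)
\end{equation}
once $d(T)$ exceeds a bound depending only on the support of $F$. Let $K_F(x,x)=\sum_{\gamma\in G(\Q)}F(x^{-1}\gamma x)$ and $J^T=\sum_\chi J_\chi^T$. We use two results of Finis and Lapid \cite[\S1 and Theorem 3.1]{FL1}. For $T\in\cC$ and $F$ of level $N$,
$$\Bigl|J^T(F)-\int_{[G]_T}K_F(x,x)\,dx\Bigr|\ll N^C\mu(F)(1+\|T\|)^Ce^{-d(T)},$$
where $\mu$ is a fixed $L^1$-Sobolev norm. For a fixed compact set $\Omega\subset G(\A)^1$,
\begin{equation}\label{1.6}
\int_{[G]_T}\#\{\gamma\in G(\Q):x^{-1}\gamma x\in\Omega\}\,dx\ll(1+\|T\|)^C .
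\end{equation}

Put $T_{N,t}=C_0\log(Nt)\rho^\vee$, where $C_0$ is a sufficiently large constant. Let $f=f_{N,t}$ or $f^\tau_{N,t}$, and $F=f*f^*$. Then $|F|\le F(1)=\|f\|_{L^2}^2$, and $F$ is supported in a fixed compact set. So for $T=T_{N,t}$ the three facts above give
\begin{equation}\label{1.7}
\|\Lambda^TR(f)\|_\HS^2=\int_{[G]_T}K_F(x,x)\,dx+O(1)\lesssim\|f\|^2_{L^2}.
\end{equation}

\subsection{}\label{s1.5}
Call a prime $p$ \emph{good} if $G$ splits over $\Q_p$ and $p$ lies outside a fixed finite set. In particular $K_p$ is then hyperspecial. By Chebotarev's theorem the good primes have positive density. Let $X_*$ be the cocharacter lattice of a split maximal torus of $M_0$ over $\Q_p$. Let $W$ and $W_Q$ be the absolute Weyl groups of $G$ and $M_Q$. The natural map $\nu\mapsto\nu_Q$ from $X_*$ to $\af_Q$ satisfies $(\nu,H)=(\nu_Q,H)$ for $H\in\af_Q$.

The Satake isomorphism identifies the spherical Hecke algebra of $M_Q(\Q_p)$ with $\C[X_*]^{W_Q}$. By Macdonald's formula, on the span of a fixed finite set of monomials $e^\nu$ the $L^2(M_Q(\Q_p))$-norms are equivalent, uniformly in $p$. Elements of such a span are supported on matrices of height $\le p^C$.

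Since $U_Q(\Q_p)\ba G(\Q_p)/K_p=M_Q(\Q_p)/(K_p\cap M_Q(\Q_p))$, the algebra $\C[X_*]^{W_Q}$ acts on constant terms of $K_p$-invariant functions. We twist this action by $\delta_Q^{-1/2}$, so that it extends the action of the Hecke algebra $\C[X_*]^W$ of $G(\Q_p)$. We fix signs so that for central $\nu$ the element $e^\nu$ is the normalized translation by $\nu(p^{-1})$. A combination of monomials with the same image $\nu_Q$ is then supported on $H_Q=\nu_Q\log p$.

\subsection{}\label{s1.6}
Let $P,P'\in\cP(M)$ be adjacent along the root $\beta$, let $M_\beta$ be the Levi subgroup generated by $M$ and the roots $\pm\beta$, and put $s=\lambda(\beta^\vee)$. With the normalization of \cite[\S\S2, 3]{Mu2}, we have on $\cA^2_\pi(P)$
$$M_{P'|P}(\lambda)=r_\beta(\pi,s)R_\beta(\pi,s).$$
Here $r_\beta(\pi,s)=\prod_vr_\beta(\pi_v,s)$, and $R_\beta(\pi,s)$ is a sum of copies of $\otimes_vR_\beta(\pi_v,s)$. Both factors are unitary for $s\in i\R$. We need the following facts, in which all constants depend only on $G$.

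\begin{enumerate}
\item[(N1)] The function $r_\beta(\pi,s)$ is meromorphic of finite order and satisfies $r_\beta(\pi,s)\ov{r_\beta(\pi,-\ov s)}=1$. Moreover $|r_\beta'/r_\beta|\le C$ for $|\Re s|\ge c$ \cite[Propositions 4.1, 5.1]{Mu2}.

\item[(N2)] In the disc $|s|\le t$ the function $r_\beta(\pi_p,s)$ has $O(t\log p)$ zeros and poles, and the orders of the poles of $R_\beta(\pi_p,s)^{-1}$ add up to $O(t\log p)$. At $\infty$ the same holds with $O(t)$. See \cite[\S\S3, 4]{Mu2} and \cite[\S5]{FLM2}. For $p$ outside a fixed finite set, $R_\beta(\pi_p,s)$ is the identity on spherical vectors.

\item[(N3)] Let $\lambda_\tau$ be the Casimir eigenvalue of $\tau$. On the $K(N)$-invariant $\tau$-isotypic subspace,
$$\int_{y_0}^{y_0+1}\|R_\beta'(\pi,iy)\|\,dy\ll\log(2+N+\lambda_\tau),\qquad y_0\in\R .$$
This is \cite[Proposition 5.16]{FLM2}, applied to the unitary twists of $\pi$. Its hypothesis (BD) holds for every $G$, uniformly over all primes, by \cite[Corollary 1.6]{GLMS}.

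\item[(N4)] The operator $\mM_L(P,\lambda)$ is a fixed finite linear combination of products of operators $M_{P'|P''}(\lambda)$ and of exactly $q=\dim\af_L^G$ first derivatives of operators attached to adjacent pairs. In each product, the coroots of the $q$ adjacency roots project to a basis of $\af_L^G$ \cite[Theorem 2]{FLM1}.
\end{enumerate}

\section{Outgoing automorphic forms}

Assume $r_0\ge1$. Fix a good prime $p\nmid N$ with $p\ll\log(2N)$, so that $p\lesssim1$. Fix an integer $b$ such that each $\C[X_*]^{W_Q}$ is generated by $b$ elements as a $\C[X_*]^W$-module. For $\mu\in X_*$ and standard $Q$, including $Q=G$, put
$$O_Q=\{\nu\in W\mu:\ (\nu,\varpi^\vee)<0\text{ for all }\varpi^\vee\in\hat\Delta_Q^\vee\},$$
$$F_Q(z)=\prod_{\nu\in O_Q}(z-e^\nu)^b=\sum_jg_{Q,j}z^j .$$
The set $O_Q$ is $W_Q$-stable, so $g_{Q,j}\in\C[X_*]^{W_Q}$.

Let $V$ be a finite dimensional space of $K(N)$-invariant automorphic forms on $[G]$, and let $u$ be an endomorphism of $V$. We call $(V,u)$ \emph{outgoing of type $\mu$} if
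\begin{equation}\label{2.1}
\sum_jg_{Q,j}\cdot(u^j\phi)_Q=0\qquad\text{for all standard $Q$ and all }\phi\in V.
\end{equation}
One may think of $u$ as a time step. Then \eqref{2.1} says that a constant term is determined by its values at earlier times and at lower heights.

\begin{prop}\label{p2.1}
Let $(V,u)$ be outgoing of type $\mu$, with $\mu$ in a fixed finite set, and let $V$ be orthogonal to the cusp forms. Let $f=f_\infty\otimes e_N$, with $f_\infty$ smooth and supported in a fixed compact set. Suppose that $R(f)$ preserves $V$ and commutes with $u$. Suppose that the eigenvalues of $R(f)$ and of $u$ on $V$ have absolute value $\ge1/2$ and $\ge p^{-C}$, respectively. Then
$$\dim V\le p^{C'}\|\Lambda^TR_\nc(f)\|_\HS^2,\qquad T=C'\log p\cdot\rho^\vee,$$
with $C'$ independent of $V$, $f$, $N$ and $p$.
\end{prop}

\begin{proof}
Put $\ell=\log p$, and let $j_0$ bound the degrees of the $F_Q$. For $a\ge j_0$ let $\sum_{j<j_0}g_jz^j$ be the remainder of $z^a$ on division by $F_Q$. By \eqref{2.1},
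$$(u^a\phi)_Q=\sum_{j<j_0}g_j\cdot(u^j\phi)_Q .$$
By homogeneity, $g_j$ is a combination of monomials $e^\nu$ in which $\nu$ is a sum of $a-j$ elements of $O_Q$. Hence there is $c_1>0$ such that all these $\nu$ satisfy
\begin{equation}\label{2.2}
(\nu,H)\le-c_1(a-j_0)\|H\|,\qquad H\in\ov{\af_Q^+}.
\end{equation}
Split $g_j$ according to the value of $\nu_Q$. Each piece has $L^1$-norm $\le p^{C_a}$. Applying \eqref{1.2} on $M_Q$, we obtain for $T\in\cC$
\begin{equation}\label{2.3}
B_Q^T(u^a\phi,H)\le p^{C_a}\sum_{j<j_0}\sum_\nu B_Q^{T+C_a\ell\rho^\vee}(u^j\phi,H+\ell\nu_Q).
\end{equation}

We now choose constants, in the following order.
\begin{itemize}
\item By \eqref{1.2} there is a fixed $Z_0\in\af_0^+$ with $\Lambda^ZR(f)=\Lambda^ZR(f)\Lambda^{Z+Z_0}$ for $Z\in\cC$. Choose $h=C_1\ell$ larger than $\|Z_0\|$ and than all $\|E_Q\|+1$.
\item Choose $a_0$ with $c_1(a_0-j_0)\ge3C_1$. From now on $a_0\le a<a_0+j_0$.
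\item Put $T_1=C_2\ell\rho^\vee$, with $C_2$ large in terms of $a_0$.
\item Put $\varrho=C_3\ell$, with $C_3$ large in terms of all previous constants.
\end{itemize}
Let $\cC_\varrho=\{Z\in\cC:\|Z\|\le\varrho\}$, and define
$$\|\phi\|_V^2=\sum_{j<j_0}\int_{\cC_\varrho}\|\Lambda^Zu^j\phi\|^2\,dZ .$$
This is a Hilbert norm on $V$. Indeed, automorphic forms are real analytic, and for large $Z$ the interior of $[G]_Z$ meets every connected component of $[G]/K(N)$. By monotonicity,
\begin{equation}\label{2.4}
\|\Lambda^Zu^j\phi\|\ll\|\phi\|_V\qquad\text{for } j<j_0,\ Z\in\cC_{\varrho-1}.
\end{equation}

We claim that a larger region is controlled at later times:
\begin{equation}\label{2.5}
\|\Lambda^Zu^a\phi\|\le p^C\|\phi\|_V\qquad\text{for all }Z\in\cC_{\varrho+h}.
\end{equation}
Let $Z'$ be the point of the cone $T_1+\ov{\af_0^+}$ nearest to $Z$. Then $Z'-Z$ lies in the dual cone and is orthogonal to $Z'-T_1$. Hence $Z\preceq Z'$ and
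$$\|Z'\|^2=\|Z\|^2+2(T_1,Z'-Z)-\|Z'-Z\|^2\le(\varrho+h)^2+\|T_1\|^2 .$$
By \eqref{1.3}, $\|\Lambda^Zu^a\phi\|^2$ is at most the sum over $Q$ of the integrals of $B_Q^{T_1}(u^a\phi,H)$ over the $H\in(T_1)_Q+\af_Q^+$ with $\varpi(H)\le\varpi(Z')$ for $\varpi\in\hat\Delta_Q$. Such an $H$ satisfies $(H,Z'-H)\ge0$, so $\|H\|\le\|Z'\|$.

Apply \eqref{2.3} with $T=T_1$. The terms on the right are $B_Q^{Z_1}(u^j\phi,(Z_1)_Q)$, where
$$Z_1=(T_1+C_a\ell\rho^\vee)^Q+H+\ell\nu_Q .$$
We have $Z_1\in T_1+\ov{\af_0^+}+O_a(\ell)$. So $Z_1-E_Q\in\cC$, by the choice of $C_2$. By \eqref{2.2},
$$\|Z_1\|^2\le\|H\|^2-6h\|H\|+O(\ell^2),$$
where the implied constant does not depend on $C_3$. The right hand side is convex in $\|H\|$. Evaluating it at the two ends of the range of $\|H\|$, we get
$$\|Z_1\|^2\le\max\bigl(0,(\varrho+h)^2-6h\varrho\bigr)+O(\ell^2)\le(\varrho-h)^2,$$
by the choice of $C_3$. Now cover the domain of integration by $O(\ell^{r_0})$ unit balls centered at points of the domain. On each ball apply \eqref{1.4}, and then \eqref{2.4} at the point $Z_1+E_Q\in\cC_{\varrho-1}$. This proves \eqref{2.5}.

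Consider the endomorphism $A=R(f)u^{a_0}$ of $V$. For $Z\in\cC_\varrho$ and $j<j_0$,
$$\Lambda^Zu^jA\phi=\Lambda^ZR_\nc(f)\bigl(\Lambda^{Z+Z_0}u^{a_0+j}\phi\bigr),$$
because the function in parentheses lies in $L^2_\nc$. By \eqref{2.5} the map from $\phi$ to this function has norm $\le p^C$. Sum over an orthonormal basis of $V$ and integrate over $Z$. This gives
$$\|A\|_\HS^2\le p^C\|\Lambda^TR_\nc(f)\|_\HS^2$$
for any $T\in\cC$ that dominates $\cC_\varrho$. On the other hand, every eigenvalue of $A$ has absolute value $\ge p^{-C}$. Putting $A$ in triangular form in an orthonormal basis, we get $\|A\|^2_\HS\ge p^{-C}\dim V$.
\end{proof}

\begin{lem}\label{l2.2}
There is a finite set of types $\mu$ with the following property. For every irreducible subrepresentation $\pi$ of $L^2([G])$ there exist $\mu$ in this set and a scalar $u$ with $|u|\ge p^{-C}$ such that \eqref{2.1} holds for all $K(N)$-invariant automorphic forms $\phi\in\pi$.
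\end{lem}

\begin{proof}
We may assume that $\pi^{K(N)}\neq0$. Let $\xi\colon X_*\to\C^\times$ be a Satake parameter of $\pi_p$, and write $|\xi(\nu)|=p^{\eta(\nu)}$. The linear form $\eta$ is bounded, since $\pi_p$ is unitary. Choose $\mu\in X_*$ such that $(\mu,w\varpi^\vee)$ and $\eta(w\varpi^\vee)$ have the same sign for all $w\in W$ and $\varpi^\vee\in\hat\Delta_0^\vee$. There are finitely many sign patterns and each defines a rational cone. So finitely many $\mu$ suffice. Put $u=\xi(\mu)$.

The module $\C[X_*]^{W_Q}\phi_Q$ has dimension $\le b$. Every character occurring in it is the restriction of $w\xi$ for some $w\in W$. For a cocharacter $\nu$ of $A_Q$, the element $\nu(p^{-1})\in A_Q(\Q_p)$ differs from $\nu(p)\in A_Q(\R)$ by a rational element and an element of a compact group. Therefore $w\eta$ agrees on $\af_Q$ with the real part of an exponent of $\phi_Q$.

By Langlands' criterion for square integrability \cite[I.4.11]{MW}, the real parts of the cuspidal exponents of $\phi$ are negative on the relevant coweights. Every exponent of $\phi_Q$ is the restriction of a cuspidal exponent. So $(w\eta)(\varpi^\vee)<0$ for all $\varpi^\vee\in\hat\Delta_Q^\vee$, which means that $w\mu\in O_Q$. Since $u=(w\xi)(w\mu)$, the element $\prod_{\nu\in O_Q}(u-e^\nu)$ vanishes at each character occurring in the module. Its $b$-th power therefore annihilates $\phi_Q$.
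\end{proof}

\begin{cor}\label{c2.3}
The dimension of the space of $K(N)$-invariant residual forms with $\Delta\le t^2$ is $\lesssim\|\Lambda^{T_{N,t}}R_\nc(f_{N,t})\|^2_\HS$. For its $\tau$-isotypic subspace the same holds with $f^\tau_{N,t}$.
\end{cor}

\begin{proof}
Take finitely many mutually orthogonal irreducible residual subrepresentations, and sort them by $\mu$. For each $\mu$ let $V$ be the sum of their subspaces in question, with $u$ acting by the scalars of Lemma \ref{l2.2}. Now use \eqref{1.1} and Proposition \ref{p2.1}.
\end{proof}

\section{Poles of global normalizing factors}

Let $\cA_\pi(P)^{N,t}$ be the space of $K(N)$-invariant vectors in $\cA^2_\pi(P)$ spanned by the eigenvectors of $\rho_\pi(P,0,\Delta)$ with eigenvalue $\le t^2$. We write $\cA_{0,\pi}(P)^{N,t}$ for its cuspidal part. For imaginary $\lambda$, the operator $\rho_\pi(P,\lambda,\Delta)$ is a scalar on each $\tau$-isotypic subspace. This scalar equals its value at $\lambda=0$ plus $\|\lambda\|^2$, and it is comparable to $1+\|\lambda\|^2+|\lambda_\pi|+\lambda_\tau$, where $\lambda_\pi$ is the Casimir eigenvalue \cite[(6.7)--(6.9)]{Mu2}.

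\begin{lem}\label{l3.1}
Let $P\subset Q$. Then
$$\dim\cA_\pi(P)^{N,t}\lesssim(Nt)^{\dim U_Q}\dim\cA_\pi(P\cap M_Q)^{N,Ct},$$
where the space on the right is formed on $M_Q$. The same holds for the cuspidal parts.
\end{lem}

\begin{proof}
We use induction in stages. The finite places contribute at most the index of $(K_f\cap Q(\A_f))K(N)$ in $K_f$, which is $N^{\dim U_Q+o(1)}$.

At infinity put $K'=K_\infty\cap M_Q(\R)$, and let $\sigma\in\Pi(K')$. A type $\tau$ in ${\rm Ind}_{K'}^{K_\infty}\sigma$ satisfies $\lambda_\tau\ge\lambda_\sigma$. Let $k_y$ be the heat kernel of $K_\infty$. The trace of $e^{-y\Omega_K}$ on the induced representation is at most
$$\dim\sigma\int_{K'}k_y\ll y^{-\dim(K_\infty/K')/2}\dim\sigma,\qquad 0<y\le1 .$$
Take $y=t^{-2}$ and note that $\dim K_\infty/K'=\dim U_Q$. So the types with $\lambda_\tau\ll t^2$ span a space of dimension $O(t^{\dim U_Q}\dim\sigma)$.
\end{proof}

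\begin{prop}\label{p3.2}
For every $P$ we have $\sum_\pi\dim\cA_\pi(P)^{N,t}\lesssim(Nt)^{\dim P}$.
\end{prop}

\begin{proof}
By Lemma \ref{l3.1} with $Q=P$ we may assume that $P=G$. By \eqref{1.1} the cusp forms contribute at most $4\|R_\cu(f_{N,t})\|_\HS^2$. Together with Corollary \ref{c2.3} and \eqref{1.7}, this bounds the sum by $\lesssim\|f_{N,t}\|_{L^2}^2\lesssim(Nt)^m$.
\end{proof}

Let $n_\beta(\pi,t)$ be the number of poles of $r_\beta(\pi,s)$ in $|s|\le t$, counted with their order.

\begin{prop}\label{p3.3}
Let $P$ be a maximal parabolic subgroup with simple root $\beta$. Then
$$\sum_\sigma\dim\cA_{0,\sigma}(P)^{N,t}\cdot n_\beta(\sigma,t)\lesssim(Nt)^m,$$
where $\sigma$ runs over the cuspidal representations of $M_P(\A)^1$.
\end{prop}

\begin{proof}
We may take $P$ standard. Let $w$ be the nontrivial Weyl element that carries $M_P$ to the Levi subgroup of a standard parabolic subgroup $P'$. Write $M(s)=M_{P'|P}(w,\lambda)$, where $s=\lambda(\beta^\vee)$. Put $\cA_\sigma=\cA_{0,\sigma}(P)^{N,t}$. For a pole $s_0$ of $r_\beta(\sigma,s)$ with $|s_0|\le t$, let $V_{\sigma,s_0}$ be the space of residues
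$$\phi=\Res_{s=s_0}E(\varphi(s),s),$$
where $\varphi(s)$ runs over the germs at $s_0$ of holomorphic functions with values in $\cA_\sigma$.

These forms are orthogonal to the cusp forms. Their only nonzero proper constant term is the one along $P'$. It is an exponential polynomial whose coefficients are those of the principal part of $M(s)\varphi(s)$. So $\phi$ and this principal part determine each other, and the sum $V$ of all the $V_{\sigma,s_0}$ is direct.

Let $k$ be the order of the pole of $r_\beta(\sigma,s)$ at $s_0$, and let $k'$ be that of $R_\beta(\sigma,s)^{-1}$. Then $(s-s_0)^{k'-k}M(s)^{-1}$ is holomorphic at $s_0$. So every principal part of order $\le k-k'$ occurs, and $\dim V_{\sigma,s_0}\ge(k-k')\dim\cA_\sigma$. By (N2),
\begin{equation}\label{3.1}
\dim V\ge\sum_\sigma\dim\cA_\sigma\cdot\bigl(n_\beta(\sigma,t)-Ct\log(2N)\bigr).
\end{equation}

Let $\mu$ be a cocharacter of $A_{P'}$ which is a negative multiple of the element of $\hat\Delta_{P'}^\vee$. Then $\mu\in O_{P'}$. On the term of $E(\varphi,s)_{P'}$ that involves $M(s)$, the element $e^\mu$ acts by a scalar $u_\sigma(s)$. This scalar is holomorphic in $s$ and has absolute value $p^{c\Re s}$. Define $u$ on $V$ by multiplying $\varphi(s)$ by $u_\sigma(s)$. Then $(u\phi)_{P'}=e^\mu\phi_{P'}$, which gives \eqref{2.1} for $P'$. Moreover $u_\sigma(s)$ is the value at $\mu$ of a Satake parameter of $E(\varphi,s)$, which gives \eqref{2.1} for $G$. So $(V,u)$ is outgoing.

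By (N1) the numbers $\Re s_0$ are bounded. Hence the eigenvalues of $u$ have absolute value $\ge p^{-C}$, and the operators $\rho(P,s_0,g)$ are uniformly bounded for $g$ near $1$. In the compact picture, the action of an element of the Lie algebra at $s_0$ differs from its action at $0$ by an operator of norm $O(t)$. As in \eqref{1.1}, it follows that $\|\rho(P,s_0,b_{Ct})-1\|\le1/2$ on $\cA_\sigma$ for large $C$. The eigenvalues of $R(f_{N,Ct})$ on $V_{\sigma,s_0}$ are among those of $\rho(P,s_0,b_{Ct})$.

Proposition \ref{p2.1} and \eqref{1.7} now give $\dim V\lesssim(Nt)^m$. The error term in \eqref{3.1} is $\lesssim t(Nt)^{\dim P}\le(Nt)^m$ by Proposition \ref{p3.2}.
\end{proof}

\begin{cor}\label{c3.4}
Let $P\in\cP(M)$, and let $\beta$ be a reduced root of $A_M$.
\begin{enumerate}
\item If $\cA_\pi(P)^{N,t}\ne0$, then $n_\beta(\pi,t)\lesssim(Nt)^m$.
\item If $M=M_0$, then $\sum_\pi\dim\cA_\pi(P)^{N,t}\cdot n_\beta(\pi,t)\lesssim(Nt)^m$.
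\end{enumerate}
\end{cor}

\begin{proof}
The dimension of $\cA_\pi(P)^{N,t}$ is the same for all $P\in\cP(M)$. So we may assume that $\beta$ is simple for $P$. Let $Q\supset P$ have Levi subgroup $M_\beta$. Lemma \ref{l3.1} and Proposition \ref{p3.3} for $M_\beta$ give
\begin{equation}\label{3.2}
\sum_\sigma\dim\cA_{0,\sigma}(P)^{N,t}\cdot n_\beta(\sigma,t)\lesssim(Nt)^{\dim Q}\le(Nt)^m .
\end{equation}
This proves (2), since all automorphic forms on $M_0$ are cuspidal.

For (1), recall that $\pi$ is a subquotient of a representation induced from $\sigma_{\lambda_0}$. Here $\sigma$ is a cuspidal representation of $M_1(\A)^1$, $M_1\subset M$, and $\lambda_0$ is real and bounded (see \cite[V.3]{MW} and \cite[(6.13)]{Mu2}). Therefore $\cA_{0,\sigma}(P_1)^{N,Ct}\ne0$ for $P_1\in\cP(M_1)$. By \eqref{3.2}, $n_\alpha(\sigma,Ct)\lesssim(Nt)^m$ for every root $\alpha$ of $A_{M_1}$.

At almost all primes, namely those not dividing $N$ and outside a fixed finite set, the normalizing factor is the eigenvalue of the intertwining operator on the spherical vector. The product formula of Gindikin and Karpelevich therefore gives
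$$r_\beta(\pi_p,s)=\prod_\alpha r_\alpha\bigl(\sigma_p,\lambda_0(\alpha^\vee)+c_\alpha s\bigr).$$
Here $\alpha$ runs over the reduced roots restricting to positive multiples of $\beta$, and the $c_\alpha>0$ depend only on the roots. By (N2) the remaining places account for $O(t\log(2N))$ zeros and poles. This proves (1).
\end{proof}

\begin{lem}\label{l3.5}
For every $\pi\in\Pi_\di(M(\A)^1)$,
$$\int_{-t}^t|r_\beta'(\pi,iy)|\,dy\ll t+\sum_{j\ge0}e^{-2^j}n_\beta(\pi,2^jt).$$
\end{lem}

\begin{proof}
Put $r(z)=r_\beta(\pi,z)$ and $g(z)=e^{z^2}/z$. Integrate $g(z-iy)r'(z)/r(z)$ over the boundary of the strip $|\Re z|\le c+1$, with $c$ as in (N1). Since $r$ has finite order, the residue theorem applies and gives
$$\frac{r'}{r}(iy)=\sum_\zeta\bigl(g(\zeta-iy)-g(-\ov\zeta-iy)\bigr)+O(1)=2\sum_\zeta\Re g(\zeta-iy)+O(1).$$
Here $\zeta$ runs over the poles of $r$ with multiplicity; the zeros are the points $-\ov\zeta$. We have
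$$|\Re g(\zeta-iy)|\ll e^{-(\Im\zeta-y)^2/2}\Bigl(1+\frac{|\Re\zeta|}{|\zeta-iy|^2}\Bigr).$$
The last fraction has integral $\pi$ over $y\in\R$. Summing over dyadic ranges of $|\zeta|$ gives the lemma.
\end{proof}

\section{Absolute convergence of the spectral side}

\begin{proof}[Proof of Theorem \ref{th1}]
Put $k=\kappa+1$. For imaginary $\lambda$ the representation $\rho_\pi(P,\lambda)$ is unitary. Hence
$$\|\rho_\pi(P,\lambda,\Delta)^{k/2}\rho_\pi(P,\lambda,f)\|\ll\|f\|_k .$$
For odd $k$ this uses $\|\Delta^{1/2}v\|^2=\|v\|^2+\sum\|X_iv\|^2$. The image of $\rho_\pi(P,\lambda,f)$ is $K(N)$-invariant, and $\mM_L(P,\lambda)$ commutes with $K$. A dyadic decomposition of the spectrum of $\Delta$ therefore gives
$$I_L(P,f)\ll\|f\|_k\sum_{t=2,4,8,\dots}t^{-k}\,\Sigma(t),$$
where
$$\Sigma(t)=\sum_\pi\int_{\|\lambda\|\le t}\bigl\|\mM_L(P,\lambda)|_{\cA_\pi(P)^{N,t}}\bigr\|_{\rm tr}\,d\lambda .$$
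It suffices to prove that $\Sigma(t)\lesssim(Nt)^\kappa$.

Decompose $\cA_\pi(P)^{N,t}$ into $K_\infty$-types, and use (N4). For each product in (N4), with roots $\beta_1,\dots,\beta_q$, take the $\lambda(\beta_i^\vee)$ as coordinates on $i(\af_L^G)^*$. The undifferentiated operators are unitary. So the integral of the operator norm is bounded by a product of $q$ one-dimensional integrals. By (N3) and Lemma \ref{l3.5} we obtain
$$\Sigma(t)\lesssim\sum_{(\beta_i)}\sum_\pi\dim\cA_\pi(P)^{N,t}\prod_{i=1}^q\Bigl(t+\sum_{j\ge0}e^{-2^j}n_{\beta_i}(\pi,2^jCt)\Bigr).$$
If $q=0$ the product is empty. If $q\geq1$, each factor is $\lesssim(Nt)^m$ by Corollary \ref{c3.4}(1). So Proposition \ref{p3.2} gives $\Sigma(t)\lesssim(Nt)^{(q+1)m}$ in all cases.

There remains the case $q=r_0\ge1$, in which $L=M=M_0$. Here we keep the first factor inside the sum over $\pi$. By Corollary \ref{c3.4}(2) and Proposition \ref{p3.2}, that sum is $\lesssim(Nt)^m$. The other factors are bounded as before, and $\Sigma(t)\lesssim(Nt)^{r_0m}$.
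\end{proof}

{\bf Remark.} Let $G$ be semisimple. Fix a good prime $p$ and a self-adjoint idempotent matrix coefficient $h_p$ of a supercuspidal representation of $G(\Q_p)$. For $N$ prime to $p$ put $f=(b_t*b_t)\otimes h_p\otimes e_N$. Then $R(f)$ is a positive operator with cuspidal image, and $\|f\|_k\ll t^k$. For large $t$, only $\gamma=1$ contributes to $K_f(x,x)$ on a fixed compact set. Hence $I_G(G,f)\ge\tr R(f)\gg t^mN^{m-\epsilon}$. So no bound as in Theorem \ref{th1} can hold for $I_G(G,f)$ with an exponent of $N$ less than $m$, or with fewer than $m$ derivatives.

\section{The non-cuspidal spectrum}

In this section $G$ is almost simple and isotropic. Then $G(\R)$ has no compact factors. Fix $\tau\in\Pi(K_\infty)$. Implied constants may depend on $\tau$, but exponents do not. Let $N\ge3$, and put
$$f=f^\tau_{N,t},\qquad F=f*f^*=F_\infty\otimes e_N .$$
We have $\|e_\tau*b_t\|_{L^\infty}\ll t^n$ and $\|e_\tau*b_t\|_{L^1}\ll1$. Hence $F(1)\lesssim N^mt^n$. For $g\in G(\R)$ let $|g|$ be the distance from $gK_\infty$ to $K_\infty$ in $\widetilde X$. Then $|g|\le 2c/t$ on the support of $F_\infty$.

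\begin{lem}\label{l5.1}
For $T\in\cC$ with $\|T\|\ll\log(Nt)$,
$$\int_{[G]_T}K_F(x,x)\,dx=F(1)\Bigl(\vol([G]_T)+O\bigl((Nt)^{-1/2}\bigr)\Bigr).$$
\end{lem}

\begin{proof}
Suppose that $g=x^{-1}\gamma x$ lies in the support of $F$. The characteristic polynomial of $\gamma$ is integral, and its roots are close to the unit circle. Since $c$ is small, Kronecker's theorem shows that they are roots of unity. They are congruent to $1$ modulo $N\ge3$, so they are equal to $1$. Thus $\gamma$ is unipotent.

Use a Hilbert--Schmidt norm for which $K_\infty$ is orthogonal. Since $\tr g_\infty=\tr1$, we have
$$\|g_\infty-1\|^2=\|g_\infty\|^2-\|1\|^2\ll|g_\infty|^2\ll t^{-2}.$$
So $\log g\in t^{-1}\mathcal B\times N\hat{\mathcal L}$, for a fixed ball $\mathcal B$ and a fixed lattice $\mathcal L$ in the Lie algebra.

Fix $x$ and a rational line of nilpotent elements. The number of nonzero $\xi$ on this line with $\Ad(x^{-1})\xi\in\mathcal B\times\hat{\mathcal L}$ equals $2\lfloor y\rfloor$ for some real $y>0$. The number with $\Ad(x^{-1})\xi\in t^{-1}\mathcal B\times N\hat{\mathcal L}$ is then $2\lfloor y/Nt\rfloor\ll\lfloor y\rfloor/Nt$. The exponentials of the nilpotent elements of $\mathcal B\times\hat{\mathcal L}$ lie in a fixed compact set. Now use \eqref{1.6} and $|F|\le F(1)$.
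\end{proof}

The next bound has the shape of the estimate for spherical functions in \cite{BP}. We derive it from the Plancherel formula.

\begin{lem}\label{l5.2}
Let $k\in C_c^\infty(G(\R))$. Suppose that $\pi(k)=\beta(\pi)\pi(F_\infty)$ for all irreducible tempered $\pi$, with scalars $|\beta(\pi)|\le1$. Then for $g$ in a fixed compact set,
$$|k(g)|\ll t^n(1+t|g|)^{-1/2}.$$
\end{lem}

\begin{proof}
For a left invariant differential operator $D$ of degree $j$, the Plancherel formula gives $\|Dk\|_{L^2}\le\|DF_\infty\|_{L^2}\ll t^{j+n/2}$. The function $Dk$ lies in a fixed finite sum of $K_\infty\times K_\infty$-types. Hence $|Dk|^2\ll\Phi_D$ pointwise, where $\Phi_D$ is the two-sided average of $|Dk|^2$ over $K_\infty$. Sobolev's inequality on a ball of radius $1/t$ in $G(\R)$ gives
$$|k(g)|^2\ll t^n\sum_{\deg D\le m}t^{-2\deg D}\int_{\mathcal B_g}\Phi_D ,$$
where $\mathcal B_g\subset\widetilde X$ is the ball of radius $C/t$ about $gK_\infty$.

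The identity component of $K_\infty$ has no nonzero fixed vector in the tangent space of $\widetilde X$ at the origin. So $\mathcal B_g$ has $\gg1+t|g|$ disjoint translates under $K_\infty$. Since $\Phi_D$ is invariant, $\int_{\mathcal B_g}\Phi_D\ll(1+t|g|)^{-1}\|Dk\|_{L^2}^2$.
\end{proof}

For a proper standard parabolic subgroup $Q$ and $g\in G(\A_f)$, let $\theta_Q(g)$ be the measure of the set of $k\in K_f$ such that
$$(k^{-1}gk)_p\in(Q(\Q_p)\cap K_p)K(N)_p\qquad\text{for all }p\mid N .$$
Far more general estimates of the type (2) below are proved in \cite{FL3}.

\begin{lem}\label{l5.3}
Fix $y\in G(\A_f)$. Let $\gamma\in G(\Q)$ be non-central, with entries of height $\le Y$. Then
\begin{enumerate}
\item $\int_{x\in G(\R),\,\|x\|\le Y}(1+t|x^{-1}\gamma x|)^{-1/2}\,dx\ll Y^Ct^{-c}$,
\item $\theta_Q(y^{-1}\gamma y)\ll Y^CN^{-c}$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $G$ is generated by rational one-parameter unipotent subgroups. A product of these gives a dominant morphism $\Psi\colon\mathbb G_a^d\to G$. After rescaling, $\Psi(\hat\Z^d)\subset K_f$.

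Let $\phi$ lie in a fixed finite dimensional translation invariant subspace of $\Q[G]\otimes\Q_v$. Composition with $\Psi$ is injective on this space. So the polynomial $w\mapsto\phi(x\Psi(w))$ has bounded degree, and it has a coefficient of size $\ge c_v\|x\|_v^{-C}\|\phi\|_v$, with $c_v=1$ for almost all $v$.

A polynomial of bounded degree with a coefficient of size $\ge1$ has size $\le\epsilon$ only on a subset of $\Z_p^d$, or of $[0,1]^d$, of measure $\le C\epsilon^c$. The constants are independent of $p$. This follows by factorization in one variable and induction on $d$. Since Haar measure is invariant under $x\mapsto x\Psi(w)$, we may apply this bound to $\phi(x\Psi(w))$ and then integrate over $x$.

For (1) take $\phi(x)=\|\Ad(x^{-1}\gamma x)\|^2-m$. It vanishes identically only if $\gamma$ acts trivially on $\widetilde X$, that is, if $\Ad\gamma=1$. Since $\|\Ad\gamma-1\|\gg Y^{-C}$, the \L ojasiewicz inequality gives $\|\phi\|_\infty\gg Y^{-C}$. If $|x^{-1}\gamma x|\le t^{-1/2}$, then $\phi(x)\ll1/t$. So such $x$ form a set of measure $\ll Y^Ct^{-c}$. The other $x$ contribute $\ll Y^Ct^{-1/4}$.

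For (2), note that the intersection of the conjugates of $Q$ is central. So one of a fixed finite set of integral polynomials $\psi$ defining $Q$ has $\phi(x)=\psi(x^{-1}\gamma x)\not\equiv0$. The coefficients of $\phi$ are rational of height $\ll Y^C$. Hence $\prod_{p\mid N}\|\phi\|_p\gg Y^{-C}$. The condition defining $\theta_Q$ implies $\phi(yk)\in N\Z_p$ for all $p\mid N$. Its measure is therefore $\ll Y^CN^{-c}\prod_{p\mid N}C\ll Y^CN^{-c/2}$.
\end{proof}

Let $\eta>0$ be small and put $Y=(Nt)^\eta$. Let $\mathbf 1_Y$ be the operator of multiplication by the characteristic function of $[G]_T$, where $T=\log Y\cdot\rho^\vee$. We assume that $Nt$ is large.

\begin{prop}\label{p5.4}
We have
$$\|\mathbf 1_YR_\nc(f)\|_\HS^2\lesssim N^mt^n\bigl(Y^{-1}+Y^C(Nt)^{-c}\bigr),$$
with $C$ and $c$ independent of $\eta$.
\end{prop}

\begin{proof}
For each maximal standard $Q$ fix a nontrivial cocharacter $\varpi$ of $A_Q$. By Langlands' spectral decomposition, $L^2_\nc$ is a direct integral of unitary representations $\Pi$ of the following kind. Each is a subquotient of a representation induced from a twisted cuspidal representation $\sigma_\lambda$ on a proper standard parabolic subgroup, contained in some maximal $Q$. Composing the central character of $\sigma_\lambda$ with $\varpi$ gives a character $\omega|\cdot|^s$ of $\Q^\times\ba\A^\times$. Here $\omega$ has finite order, and we regard it as a character of $\hat\Z^\times$. We call $(Q,\omega,s)$ a \emph{parameter} of $\Pi$. Only those $\Pi$ matter which contain $\tau$ and a $K(N)$-invariant vector. We construct test functions that detect the parameter at three sets of places.

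\emph{The primes dividing $N$.} Let $\mathbf G=K_f/K(N)$. Let $\mathbf Q$ and $\mathbf U$ be the images in $\mathbf G$ of $Q(\A_f)\cap K_f$ and $U_Q(\A_f)\cap K_f$. Let $\mathbf B$ be the group generated by $\mathbf U$ and the image of $\varpi(\hat\Z^\times)$. For a character $\omega$ of $\mathbf B/\mathbf U$, let $e_\omega$ be the corresponding idempotent of $\mathbf B$, viewed as a function on $K_f$. Put
$$\zeta_\omega(g)=[\mathbf G:\mathbf Q]\int_{K_f}e_\omega(k^{-1}gk)\,dk .$$
On an irreducible representation $\vartheta$ of $\mathbf G$ this class function acts by the scalar $[\mathbf G:\mathbf Q]\dim\vartheta_\omega/\dim\vartheta\ge0$, where $\vartheta_\omega$ is the $\omega$-eigenspace of $\mathbf B$.

Suppose that $\vartheta$ occurs in a representation $\Pi$ with parameter $(Q,\omega,s)$. By Frobenius reciprocity, $\omega$ defines a character of $\mathbf B/\mathbf U$ and $\vartheta_\omega\neq0$. This space is $\mathbf Q$-stable and generates $\vartheta$. Hence $\dim\vartheta\le[\mathbf G:\mathbf Q]\dim\vartheta_\omega$, and so
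\begin{equation}\label{5.1}
\Pi(\zeta_\omega)\ge\Pi(e_N).
\end{equation}
On the other hand $\sum_\omega|e_\omega|$ is $[\mathbf G:\mathbf U]$ times the characteristic function of $\mathbf B$. So by \S\ref{s1.2},
\begin{equation}\label{5.2}
\sum_\omega|\zeta_\omega(g)|\le[\mathbf G:\mathbf Q][\mathbf G:\mathbf U]\,\theta_Q(g)\lesssim N^m\theta_Q(g).
\end{equation}
We regard $\zeta_\omega$ as a function on $\prod_{p\mid N}G(\Q_p)$.

\emph{The infinite place.} Let $\nu$ be the infinitesimal character of a unitary representation containing $\tau$, viewed on the space $\mathfrak h\supset\af_0$ of \cite{A4}. Then $\Re\nu$ is bounded in terms of $\tau$. If $\Pi$ has parameter $(Q,\omega,s)$, then $\nu(\mu)=s$ for some $\mu\in W\varpi$. So $s$ lies in a fixed vertical strip. Cover this strip by discs $D_j$ with centers $s_j$ and radius $c/\log Y$, such that the doubled discs $2D_j$ have bounded overlap.

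Let $\psi$ be the Laplace transform of a function in $C_c^\infty(\R)$, with $\psi\ge0$ on $i\R$ and $\psi(0)=1$. For a small constant $\epsilon_0>0$ put
$$\hat\alpha_j(\nu)=\sum_{\mu\in W\varpi}\psi\bigl(\epsilon_0(\nu(\mu)-i\Im s_j)\bigr).$$
Since $\psi'$ is bounded in vertical strips, $\Re\hat\alpha_j(\nu)\ge1/2$ when the parameter $s$ lies in $D_j$. For all $\nu$ as above,
\begin{equation}\label{5.3}
\sum_j{\rm area}(D_j)\,|\hat\alpha_j(\nu)|^2\ll1 .
\end{equation}
By Arthur's multiplier theorem \cite[Theorem III.4.2]{A4} there are smooth functions $f_j$, supported in a fixed compact set, with $\pi(f_j)=\hat\alpha_j(\nu_\pi)\pi(e_\tau*b_t)$ for all irreducible $\pi$.

\emph{The amplifier.} Let $\mathbb P$ be the set of good primes in $[Y/2,Y]$ that do not divide $N$. Then $|\mathbb P|\gg Y/\log Y$. For $z\in\C^\times$ put
$$q_z=\prod_{\mu\in W\varpi}(e^\mu-z)\in\C[X_*]^W .$$
Let $\langle\cdot,\cdot\rangle_p$ be the inner product of $L^2(G(\Q_p))$. By \S\ref{s1.5} and compactness, $\|q_z\|_p\asymp(1+|z|)^{|W\varpi|}$, uniformly in $p$ and $z$. Moreover $\|q_z-q_{z_0}\|_p\ll|z/z_0-1|\,\|q_{z_0}\|_p$ for $z/z_0$ near $1$. Hence, for $|z/z_0-1|$ less than a small constant,
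$$a_p(z,z_0)=1-\frac{q_z*q_{z_0}^*}{\langle q_z,q_{z_0}\rangle_p}$$
is holomorphic in $z$ and has bounded $L^2$-norm. Its value at the identity is $0$, so it vanishes on $K_p$. It acts as the identity on every spherical vector killed by $q_z$.

Let $z_p(s)$ be the value of $\omega|\cdot|^s$ at $p^{-1}\in\Q_p^\times$. For $s\in2D_j$ define a function on $\prod_{p\in\mathbb P}G(\Q_p)$ by
$$A_{\omega,j}(s)=\frac1{|\mathbb P|}\sum_{p\in\mathbb P}a_p\bigl(z_p(s),z_p(s_j)\bigr).$$
The summands have disjoint supports. Therefore
\begin{equation}\label{5.4}
\|A_{\omega,j}(s)*A_{\omega,j}(s)^*\|_{L^\infty}\le\|A_{\omega,j}(s)\|_{L^2}^2\ll|\mathbb P|^{-1}.
\end{equation}
If $\Pi$ has parameter $(Q,\omega,s')$ with $s'\in D_j$, then $q_{z_p(s')}$ kills the $K_p$-invariant vectors of $\Pi$. So the eigenvalue of $A_{\omega,j}(s)$ on $\Pi$ is a holomorphic function of $s$ which equals $1$ at $s'$. By the mean value inequality, its square integral over $2D_j$ is $\gg(\log Y)^{-2}$.

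\emph{Conclusion.} Put
$$F_j=\sum_Q\sum_\omega\int_{2D_j}(f_j*f_j^*)\otimes\zeta_\omega\otimes\bigl(A_{\omega,j}(s)*A_{\omega,j}(s)^*\bigr)\,d\Re s\,d\Im s,$$
with the characteristic function of $K_p$ at all remaining primes. Here $f_j$, $\zeta_\omega$ and $A_{\omega,j}$ depend on $Q$. Each term acts as a positive operator in every unitary representation. By \eqref{5.1} and the two lower bounds just established,
$$R_\nc(F)\le C(\log Y)^2\sum_jR(F_j).$$
So it suffices to bound $\int_{[G]_T}K_{F'}(x,x)\,dx$ uniformly over the finite partial sums $F'$ of $\sum_jF_j$.

Fix $Q$, $\omega$ and the components of $g$ at $\mathbb P$. By \eqref{5.3} and \eqref{5.4}, the sum over $j$ is $O(|\mathbb P|^{-1})$ times a function of $g_\infty$ to which Lemma \ref{l5.2} applies. With \eqref{5.2} we get
\begin{equation}\label{5.5}
|F'(g)|\lesssim\frac{N^mt^n}{Y}\,(1+t|g_\infty|)^{-1/2}\sum_Q\theta_Q(g_f).
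\end{equation}
On the support of $F'$, the component $g_\infty$ is bounded and $g_f$ has denominator $\le Y^C$.

By reduction theory, $[G]_T$ is covered by the points $xyk$ with $x\in G(\R)$, $\|x\|\le Y^C$, $y$ in a fixed finite subset of $G(\A_f)$, and $k\in K_f$. So at most $Y^C$ elements $\gamma$ contribute to the integral, and all have height $\le Y^C$. By \eqref{5.5} the finitely many central $\gamma$ contribute $\lesssim N^mt^n/Y$. By \eqref{5.5} and Lemma \ref{l5.3}, each of the others contributes $\lesssim N^mt^nY^C(Nt)^{-c}$.
\end{proof}

\begin{theo}\label{th5.5}
For every sufficiently small $\eta>0$ there exists $\delta>0$ such that, with $T=T_{N,t}$,
$$\|\Lambda^TR_\nc(f)\|_\HS^2+\|(1-\mathbf 1_Y)R_\cu(f)\|_\HS^2+\|\mathbf 1_YR_\nc(f)\|_\HS^2\ll N^mt^n(Nt)^{-\delta}.$$
\end{theo}

\begin{proof}
The square of the Hilbert--Schmidt norm is additive over $L^2_\cu\oplus L^2_\nc$, and $\Lambda^T$ fixes cusp forms. Hence the first two terms add up to
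$$\|\Lambda^TR(f)\|_\HS^2-\|\mathbf 1_YR(f)\|_\HS^2+\|\mathbf 1_YR_\nc(f)\|_\HS^2 .$$
The complement of the support of $\mathbf 1_Y$ has volume $O(Y^{-c})$. By \eqref{1.7} and Lemma \ref{l5.1}, the difference of the first two terms here is therefore $\ll F(1)(Y^{-c}+(Nt)^{-1/2})+1$. Now apply Proposition \ref{p5.4} with $\eta$ small.
\end{proof}

For bounded $Nt$, the bound for $\|\Lambda^TR_\nc(f)\|_\HS$ follows from \eqref{1.7}. So it holds for all $N\ge3$ and $t\ge2$. By Corollary \ref{c2.3},
\begin{equation}\label{5.6}
\dim\{\phi\in(L^2_\re)^{K(N)}:\ e_\tau\phi=\phi,\ \Delta\le t^2\}\ll N^mt^n(Nt)^{-\delta/2}.
\end{equation}

\section{Limit multiplicities and Weyl's law}

If $G$ is anisotropic, there is no non-cuspidal spectrum and the assertions below are classical. So we keep the assumptions of \S5. Let $\Pi^\tau_{N,t}$ be the projection onto the $K(N)$-invariant $\tau$-isotypic vectors with $\Delta\le t^2$. By \eqref{1.1}, for every bounded operator $A$,
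\begin{equation}\label{6.1}
\|A\,\Pi^\tau_{N,t}\|_\HS\le2\|A\,R(f^\tau_{N,t})\|_\HS .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}]
Put $F=h\otimes e_N$. The polynomials $J^T_\chi(F)$ have degree $\le r_0$. So $J_\chi(F)=\sum_ic_iJ^{T_i}_\chi(F)$, where the $c_i$ and $T_i$ are independent of $\chi$ and $N$, and \eqref{1.5} holds at each $T_i$. Choose $N_0\ge3$ such that $F$ is bi-invariant under $K(N_0N)$, and such that $T_i\preceq T_{N_0,2}$ for all $i$.

Let $\Pi$ be the projection onto the $K(N_0N)$-invariant vectors that transform under the finitely many $K_\infty$-types of $h$. Put $A=R(\Delta)^{-n}\Pi$. Then $R(F)=AR(\Delta^n*F*\Delta^n)A$, and the middle factor has norm $O_h(1)$. Let $\Pi_\chi$ and $\Pi_\nc$ be the projections onto $L^2_\chi$ and $L^2_\nc$. They commute with $A$. So by \eqref{1.5},
$$\sum_{\chi\in\mX_\nc}|J^{T_i}_\chi(F)|\ll\sum_{\chi\in\mX_\nc}\|\Lambda^{T_i}\Pi_\chi A\|_\HS^2=\|\Lambda^{T_i}\Pi_\nc A\|_\HS^2 .$$
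Decompose the spectrum of $\Delta$ dyadically. By \eqref{6.1} and Theorem \ref{th5.5}, the right hand side is
$$\ll\sum_{t=2,4,8,\dots}t^{-4n}N^{m-\delta}t^n\ll N^{m-\delta}.$$
The same decomposition and \eqref{5.6} bound $\|R_\re(F)\|_{\rm tr}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
For $\chi\notin\mX_\nc$ we have $J_\chi(F)=\tr R_\chi(F)$. Let $K^S(N)$ be the part of $K(N)$ away from $S$. It has volume $N^{-m+o(1)}$. So Theorem \ref{th2} gives
$$J(h\otimes\mathbf 1_{K^S(N)})-\tr R_\di(h\otimes\mathbf 1_{K^S(N)})=O(N^{-\delta/2}).$$
By \cite[Corollary 3.3]{FLM2}, the first term tends to $\vol([G])h(1)$. Hence so does the second. By Sauvageot's criterion \cite[Theorem 1.2]{FLM2}, this convergence for all $h$ implies the limit multiplicity property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th4}]
Fix $N\ge3$ with $G(\Q)\cap K(N)\subset\Gamma$. Then $L^2(\Gamma\ba G(\R))$ is a $G(\R)$-invariant subspace of $L^2([G])^{K(N)}$, compatibly with the cuspidal and residual subspaces. On its $\tau$-isotypic part, $\Delta$ corresponds to $\dim\tau$ copies of the Bochner Laplacian plus a constant. So the bound for $N_\re$ follows from \eqref{5.6}.

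Let $\Pi_t\le\Pi^\tau_{N,t}$ be the spectral projection belonging to this subspace, and let $\Pi_\cu$ be the projection onto $L^2_\cu$. Then $\dim\tau\cdot N_\cu(\lambda;\tau)=\|\Pi_\cu\Pi_t\|_\HS^2$, with $t^2=\lambda+O(1)$. By \eqref{6.1} and Theorem \ref{th5.5},
\begin{align*}
\|\Pi_\cu\Pi_t\|_\HS^2&=\|\mathbf 1_Y\Pi_t\|_\HS^2-\|\mathbf 1_Y\Pi_\nc\Pi_t\|_\HS^2+\|(1-\mathbf 1_Y)\Pi_\cu\Pi_t\|_\HS^2\\
&=\|\mathbf 1_Y\Pi_t\|_\HS^2+O(t^{n-\delta}).
\end{align*}
The main term is $\dim\tau$ times the integral, against $\mathbf 1_Y$, of the pointwise trace of the spectral function of the Bochner Laplacian.

We use the local Weyl law, which follows from the wave equation method of \cite{Ho} and finite propagation speed. At a point where the injectivity radius is at least $\varrho\in[1/t,1]$, this trace equals
$$\frac{\dim\tau}{(4\pi)^{n/2}\,\Gamma(\frac n2+1)}\,t^n+O(t^{n-1}/\varrho).$$
Since $\Gamma$ is torsion free, the injectivity radius on the support of $\mathbf 1_Y$ is $\gg Y^{-C}$. The complement of this support has volume $O(Y^{-c})$. So the total error is $O(t^{n-1}Y^C+t^nY^{-c}+t^{n-\delta})$. For small $\eta$ this saves a power of $t$.
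\end{proof}

\end{document}
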